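\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{rema}[prop]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\G}{\mathcal{G}}

\title[A universal Riemannian $3$-manifold]{Weyl's embedding problem in arbitrary genus: a universal Riemannian $3$-manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a complete real analytic metric on $\R^3$ in which every closed orientable surface, with any smooth Riemannian metric, has a smooth isometric embedding. The main step is to embed a given surface in some $3$-manifold in a way that survives all small perturbations of both metrics. These embeddings are of mixed type. We also show that, in negative Euler characteristic, strictly convex immersions into a fixed $3$-manifold realize only a meagre set of metrics.
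\end{abstract}

\maketitle

\section{Introduction}

Weyl \cite{W} asked whether every metric of positive curvature on $\mathbb S^2$ is induced by a convex surface in $\R^3$. Nirenberg \cite{N} and Pogorelov \cite{P} proved that it is. Pogorelov also began the study of the problem in a Riemannian $3$-manifold $(N,\bar g)$, and Labourie \cite{La1} later treated it by pseudo-holomorphic curves. Curvature estimates were obtained by Guan and Lu \cite{GL}, and the linearized problem was solved by Li and Wang \cite{LW}. Lu \cite{Lu} found an estimate that is independent of the position of the surface, and derived an existence theorem from it. See Li and Su \cite{LS} for recent work.

These existence theorems concern the sphere, and the surfaces they produce are convex. Let $\nu$ be the unit normal and $h$ the second fundamental form of a surface $(\Sigma,g)$ in $N$, and let $R,\bar R$ be the scalar curvatures. The basic assumption of \cite{Lu} is the ellipticity condition
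\begin{align}\label{ellip}
\det(h^i_j)=\frac{R-\bar R}{2}+\overline{Ric}(\nu,\nu)>0 .
\end{align}

Much less is known in higher genus. A metric of curvature greater than $-1$ on a closed orientable surface of genus at least two is induced by a convex surface in a hyperbolic manifold, by Gromov \cite{G} and Labourie \cite{La2}, but that manifold depends on the metric. In Euclidean $\R^3$, every closed orientable surface has a $C^1$ isometric embedding \cite{Na,K}. Smooth embeddings meet global obstructions, for instance the compatibility conditions of Han and Lin \cite{HL} for tori, and they may fail to exist even locally \cite{O1,LuW}. With one more dimension, every closed surface has a smooth isometric immersion into $\R^4$ \cite{O2}.

This leaves the question whether there is any one Riemannian $3$-manifold in which the smooth embedding problem can be solved for all closed surfaces. To our knowledge it was not even known whether, in genus at least two, some $3$-manifold realizes a nonempty open set of smooth metrics. We answer both questions. Throughout, closed surfaces are connected, and metrics are $C^\infty$.

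\begin{theo}\label{thm-universal}
Let $g_E$ be the Euclidean metric and let $\lambda>1$. There is a real analytic metric $\bar g$ on $\R^3$, with $\lambda^{-1}g_E\le \bar g\le\lambda g_E$, such that every closed orientable Riemannian surface has a $C^\infty$ isometric embedding into $(\R^3,\bar g)$.
\end{theo}

There is no assumption on the genus or on the curvature. The property is moreover generic, and orientability can be dropped.

\begin{theo}\label{thm-generic}
Let $N$ be a connected noncompact $3$-manifold without boundary. The complete metrics on $N$ in which all closed orientable Riemannian surfaces embed smoothly and isometrically form a residual set in the $C^\infty_{loc}$ topology. There is also a complete connected Riemannian $3$-manifold in which all closed Riemannian surfaces, orientable or not, so embed.
\end{theo}

Such a manifold cannot have both bounded curvature and positive injectivity radius. Otherwise a closed hyperbolic surface, scaled to be very small, would lie in a convex ball, and the Gauss equation would fail at its farthest point from the center. So no compact or homogeneous manifold has this property.

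Both theorems follow from a stability result, which is the main point of the paper.

\begin{theo}\label{thm-stable}
There is an integer $l$ with the following property. For every closed Riemannian surface $(\Sigma,g_0)$ there is a metric $\bar g_0$ on $\Sigma\times\R$, equal to $g_0+dz^2$ along $\{z=0\}$, such that for each $a>0$ there is $\delta>0$ as follows. If $g$ and $\bar g$ are metrics on $\Sigma$ and $\Sigma\times[-a,a]$ with
\begin{align*}
\|g-g_0\|_{C^l}+\|\bar g-\bar g_0\|_{C^l}<\delta,
\end{align*}
then $(\Sigma,g)$ has a $C^\infty$ isometric embedding into $(\Sigma\times(-a,a),\bar g)$.
\end{theo}

To obtain such results one has to give up (\ref{ellip}). Under that condition the linearized operator has index $3\chi(\Sigma)$. This index count is classical, and we include a proof of its nonlinear consequence.

\begin{theo}\label{thm-convex}
Let $\Sigma$ be a closed surface with $\chi(\Sigma)<0$, and let $(N^3,\bar g)$ be any Riemannian manifold. The metrics induced on $\Sigma$ by smooth immersions into $N$ satisfying (\ref{ellip}) form a meagre set in the $C^\infty$ topology.
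\end{theo}

\medskip

We describe the proof of Theorem \ref{thm-stable}. The linearized equation involves only $g$ and $h$, and any tensor $h$ is a second fundamental form in some ambient metric. We take $h$ definite except on a thin annulus, where it is indefinite. In the annulus, each of the two families of asymptotic curves spirals from both sides onto one closed curve, along which the linearized equation is damped. The annulus then absorbs arbitrary data arriving from its two boundary circles. The rest of $\Sigma$ therefore behaves like a surface with boundary on which no boundary condition is imposed, and there the cokernel disappears.

If a closed asymptotic curve attracts at an exponential rate, this argument gives only finitely many derivatives. We require instead that its return map have contact of order three with the identity. This amounts to four scalar conditions on $h$. We preserve them during a Nash--Moser iteration by means of four infinitesimal bendings, which a suitable choice of the ambient curvature makes effective.

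Several tools come from earlier work. Tricomi type equations were used for local isometric embedding by Lin \cite{Lin}, and our weighted estimate near the parabolic curves is of the kind used by Oleinik \cite{Ol}. The competition between damping and contraction is familiar from Moser \cite{M}, and we handle it with an inequality of Lasota--Yorke type \cite{LY}. Closed asymptotic curves also play a central role in the rigidity problem for tight surfaces, see Han and Khuri \cite{HK}.

\medskip

Section 2 contains notation and the implicit function theorem that we use. The linearized equation is solved in the elliptic region in section 3 and in the hyperbolic region in section 4. Theorem \ref{thm-stable} is proved in section 5, and the other theorems in section 6. The Appendix contains the proof of Lemma \ref{NM}.

\section{Preliminary}

Let $X$ be an immersion with induced metric $g$ and second fundamental form $h=\langle\bar\nabla\nu,\cdot\rangle$. For a $1$-form $\tau$, put $(S_g\tau)_{ij}=\frac12(\nabla_i\tau_j+\nabla_j\tau_i)$. The variation field $dX(\tau^\sharp)+\zeta\nu$ changes $g$ at the rate $2(S_g\tau+\zeta h)$. Thus the linearized equation is
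\begin{align}\label{lin}
S_g\tau+\zeta h=f .
\end{align}
Our tensors $h$ will vanish nowhere. Then (\ref{lin}) says that $S_g\tau=f$ modulo $h$, and $\zeta=\langle f-S_g\tau,h\rangle/|h|^2$ is determined by $\tau$. We use two forms of this system.

First, in coordinates $(x,y)$ with $h_{xx}\ne0$, write
\begin{align*}
h=h_{xx}\big((dx+b\,dy)^2+k\,dy^2\big),\quad D=\partial_y-b\,\partial_x,\quad u=\tau(\partial_x),\quad v=\tau(D).
\end{align*}
Put $F=2f(\partial_x,D)$ and $G=f(D,D)-kf(\partial_x,\partial_x)$. Then (\ref{lin}) is equivalent to
\begin{align}\label{sysA}
Du+v_x=a_1u+a_2v+F,\qquad Dv-ku_x=a_3u+a_4v+G .
\end{align}
The $a_i$ are smooth functions of $g,\partial g,b,\partial b$ and $k$. They contain no derivative of $k$.

Second, suppose that $h$ is indefinite, with independent unit null fields $Z_1,Z_2$. For $\{i,j\}=\{1,2\}$ write $\nabla_{Z_i}Z_i=-c_iZ_i+\mu_iZ_j$ and $w_i=\tau(Z_i)$. Then (\ref{lin}) is equivalent to
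\begin{align}\label{sysB}
Z_iw_i+c_iw_i=\mu_iw_j+F_i,\qquad F_i=f(Z_i,Z_i).
\end{align}

\medskip

We write $|\cdot|_m$ for the $C^m$ norm, $\|\cdot\|_m$ for the $H^m$ norm and $\|\cdot\|$ for the $L^2$ norm. We use freely the standard interpolation, product and composition inequalities \cite{H}, in particular
\begin{align}\label{prod}
|a|_j|w|_{m-j}\le C\big(|a|_0|w|_m+|a|_m|w|_0\big),
\end{align}
which also holds with Sobolev norms on $w$. Put $A_m=1+|g|_m+|h|_m$. We call solutions $w$ of a linear problem \emph{tame} in the datum $f$ if
\begin{align*}
|w|_m\le C_m\big(|f|_{m+d}+A_{m+d}|f|_d\big)\qquad\text{for all } m\ge0 ,
\end{align*}
uniformly for the pairs $(g,h)$ under consideration. These pairs are smooth and \emph{near} a fixed pair, which means that they lie in a sufficiently small $C^d$ neighborhood of it. Here $d$ is an absolute integer which may increase from one statement to the next. Neither $d$ nor the neighborhood depends on $m$. A composition of tame estimates is tame.

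If both null directions of $h$ are transverse to the circles of an annulus $\mathbb S^1\times[t_0,t_1]$, then (\ref{sysB}) is strictly hyperbolic. By the classical energy method, its Cauchy problem has a unique smooth solution, which is tame in $f$ when the Cauchy data vanish.

The following form of the Nash--Moser theorem is proved in the Appendix.

\begin{lemm}\label{NM}
Let $\Psi$ map the smooth sections $W$ of a vector bundle over $\Sigma$ with $|W|_{2d}\le\delta_0$ to smooth sections of another bundle. Suppose that there are linear operators $\Psi'(W)$ such that:
\begin{enumerate}
\item $|\Psi(W)|_m\le C_m(1+|W|_{m+d})$ for all $m$;
\item $|\Psi'(W)V|_d\le C_0|V|_{2d}$, and if $|W+V|_{2d}\le\delta_0$, then
\[|\Psi(W+V)-\Psi(W)-\Psi'(W)V|_d\le C_0|V|_{2d}^2;\]
\item for every smooth $f$ there is a smooth $V$ with $\Psi'(W)V=f$ and
\[|V|_m\le C_m\big(|f|_{m+d}+(1+|W|_{m+d})|f|_d\big)\quad\text{for all }m.\]
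\end{enumerate}
Then $\Psi$ has a smooth zero provided $|\Psi(0)|_d\le\delta_1$. Here $\delta_1>0$ depends only on the bundles, $d$, $\delta_0$ and the $C_m$ with $m\le 23d$.
\end{lemm}

\medskip

Finally we divide the surface. Fix $(\Sigma,g_0)$. Let $(r,\varphi)$ be geodesic polar coordinates about a point, with orthonormal frame $e_r,e_\varphi$, and put
\begin{align*}
Z(\theta)=\cos\theta\,e_\varphi+\sin\theta\,e_r .
\end{align*}
Near a circle of small radius we have $\nabla_{e_\varphi}e_\varphi=-\kappa e_r$ with $\kappa>0$. The geodesics that cross this circle in the direction $Z(2\pi/3)$ foliate a neighborhood of it, and so do those with direction $Z(-\pi/6)$. On a thin annulus we obtain unit vector fields $Y_\pm$ with $\nabla_{Y_\pm}Y_\pm=0$ and
\begin{align}\label{angles}
Y_-=Z(\alpha),\quad Y_+=Z(\beta),\qquad \frac\pi2<\alpha<\frac{3\pi}4,\quad -\frac\pi4<\beta<0 .
\end{align}
In this annulus choose radii
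\begin{align*}
r_-<r_0<r_1<r'<r''<r_2<r_3<r_+ ,
\end{align*}
and set
\begin{align*}
E_-=\{r\le r_-\},\quad E_+=\Sigma\setminus\{r<r_+\},\quad \Omega=\{r_0\le r\le r_3\},\quad \Gamma_i=\{r=r_i\},
\end{align*}
where $i=1,2$. Near $\partial E_\pm$ we use coordinates $(x,y)\in\mathbb S^1\times[-y_0,y_0]$ in which $\partial E_\pm=\{y=0\}$ and $\partial_y=-Y_\pm$. Then $E_\pm$ is the side $y\ge0$. We take $y_0$ so small that these collars miss $\Omega$.

\section{A priori estimate in the elliptic region}

Let $E$ be $E_-$ or $E_+$, and let $U=\{0\le y\le y_0\}$. Fix a Riemannian metric $h^*$ on $E$ that equals $dx^2+dy^2$ on $U$. Fix a smooth function $k_0$ with $k_0(s)=s$ for $s\le\frac12$, $0<k_0(s)\le1$ for $s>0$, and $k_0(s)=1$ for $s\ge1$. For small $\epsilon>0$ define
\begin{align*}
h^\epsilon=dx^2+k_0(y/\epsilon)\,dy^2\quad\text{for }|y|\le y_0,\qquad h^\epsilon=h^*\quad\text{on }E\setminus U .
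\end{align*}

\begin{prop}\label{prop-ell}
There is $\epsilon>0$ such that the following holds on $E'=E\cup\{-\eta\le y\le0\}$, for each $0<\eta\le y_0$.
\begin{enumerate}
\item If $(g,h)$ is near $(g_0,h^\epsilon)$ and $k=0$ on $\partial E$, then (\ref{lin}) has a smooth tame solution for every smooth $f$.
\item For $(g,h)=(g_0,h^\epsilon)$ and $f=0$, the traces $\tau(\partial_y)|_{\partial E}$ of smooth solutions form an infinite dimensional space.
\end{enumerate}
\end{prop}

We begin with an energy estimate that does not involve $k_y$. It will allow us to treat $h^\epsilon$ as a perturbation of $h^*$.

\begin{lemm}\label{energy}
Let $u,v$ be smooth on $U$, vanish near $y=y_0$, and solve (\ref{sysA}) with $k\ge0$. Then
\begin{align*}
\|v\|_1+\sup_y\|(u,v)(\cdot,y)\|_{L^2(\mathbb S^1)}\le CM,
\end{align*}
where $M=\|u\|+\|v\|+\|F\|+\|G\|+\|G_x\|+\|v_x(\cdot,0)\|_{L^2(\mathbb S^1)}$. The constant depends only on bounds for $b,b_x,k,a_i,\partial_xa_i$.
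\end{lemm}

\begin{proof}
Let $I=\int_U\big((Du)^2+ku_x^2\big)$. Multiply the two equations by $Du$ and $-u_x$, and add. Since
\begin{align*}
\int_U(Du\,v_x-u_xDv)=\int_U(u_yv_x-u_xv_y)=-\int_{y=0}uv_x,
\end{align*}
an integration by parts in $x$ gives
\begin{align*}
I=\int_{y=0}uv_x+\int_U Du\,(a_1u+a_2v+F)+\int_U\Big(\tfrac12(a_3)_xu^2+u(a_4v)_x+uG_x\Big).
\end{align*}
The first equation gives $\|v_x\|\le \sqrt I+CM$. From $\frac{d}{dy}\int u^2dx=\int(2uDu-b_xu^2)dx$ we get $\sup_y\|u(\cdot,y)\|\le C(\sqrt I+M)$. Hence $I\le CM(\sqrt I+M)$, so $I\le CM^2$. The second equation now bounds $\|Dv\|$, and the lemma follows.
\end{proof}

Next we choose boundary conditions. If $h$ is definite on all of $E$, then in isothermal coordinates of $h$ the equation $S_g\tau=f$ modulo $h$ is a generalized Cauchy--Riemann system. Prescribing $v$ on $\partial E$ is a Riemann--Hilbert condition. This is a regular elliptic boundary value problem \cite{V}: it is Fredholm on $H^1$, and its solutions are smooth when the data are.

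For $(g_0,h^*)$ and with no boundary condition, the operator maps $H^1$ onto $L^2$. Indeed, its range is closed. An element of the annihilator, extended by zero to $y<0$, solves the adjoint system across $\partial E$, where $h^*$ is extended as $dx^2+dy^2$. It vanishes by Carleman's unique continuation theorem \cite{V}, since $E$ is connected.

Choose finitely many smooth forms whose images span a complement to the range of the problem with $v(\cdot,0)=0$. Let $\mathcal W\subset C^\infty(\mathbb S^1)$ be the span of their traces $v(\cdot,0)$. On forms with $v(\cdot,0)\in\mathcal W$ the operator is then onto, with a finite dimensional kernel $\mathcal N$. Hence the problem
\begin{align}\label{bvp}
S_g\tau+\zeta h=f\ \text{ on }E,\qquad v(\cdot,0)\in\mathcal W,\qquad \tau\perp\mathcal N\ \text{ in }L^2(E,g_0)
\end{align}
is uniquely solvable in $H^1$ when $(g,h)=(g_0,h^*)$.

Let $\mathcal C_\delta$ be the set of smooth pairs $(g,h)$ on $E$ such that $|g-g_0|_3\le\delta$, such that $|h-h^*|_3\le\delta$ on $E\setminus\{y<\delta\}$, and such that on $U$
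\begin{align*}
h_{xx}>0,\qquad |b|_3\le\delta,\qquad 0\le k\le2,\qquad |k_x|\le1 .
\end{align*}
Fix a cutoff function $0\le\psi(y)\le1$ that equals $1$ on $[0,y_0/2]$ and vanishes near $y_0$.

\begin{lemm}\label{basic}
There are $\delta>0$ and $C$ such that, for $(g,h)\in\mathcal C_\delta$, every smooth solution of (\ref{bvp}) satisfies $\|\tau\|+\|v(\cdot,0)\|\le C\|f\|_1$.
\end{lemm}

\begin{proof}
Apply Lemma \ref{energy} to $\psi\cdot(u,v)$. The terms containing $\psi'$ are controlled by the interior elliptic estimate. Since $\mathcal W$ has finite dimension,
\[\|v_x(\cdot,0)\|\le C\|v(\cdot,0)\|\le C\|\psi v\|^{1/2}\|\psi v\|_1^{1/2}.\]
Hence, uniformly for small $\delta$,
\begin{align}\label{first}
\|\psi v\|_1+\sup_y\|\psi\cdot(u,v)(\cdot,y)\|\le C(\|\tau\|+\|f\|_1).
\end{align}

It remains to bound $\|\tau\|$. If this is impossible, there are $\delta_n\to0$, pairs in $\mathcal C_{\delta_n}$, and solutions with $\|\tau_n\|=1$ and $\|f_n\|_1\to0$. The $\tau_n$ are bounded in $H^1$ on each compact subset of the interior. By (\ref{first}) their $L^2$ norms on $\{y<s\}$ are at most $C\sqrt s$. So a subsequence converges in $L^2(E)$ to a form $\tau\perp\mathcal N$ with $\|\tau\|=1$, which solves the homogeneous equation for $(g_0,h^*)$ in the interior.

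By (\ref{first}), its component $v$ is in $H^1(U)$ and has trace in $\mathcal W$. The system (\ref{sysA}), now with $k=1$ and $b=0$, shows that $u\in H^1(U)$ as well. Uniqueness in (\ref{bvp}) gives $\tau=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-ell}]
Take $\epsilon=\delta<y_0/4$, with $\delta$ as in Lemma \ref{basic}.

\emph{Step 1: higher estimates on $E$.} Consider pairs near $(g_0,h^\epsilon)$ with $k\ge0$ on $\partial E$. They belong to $\mathcal C_\delta$ and satisfy $k\ge y/C$ on $U$. For a smooth solution of (\ref{bvp}) and $m\ge1$, put $w=\psi\cdot(u,v)$ and
\begin{align*}
R_m=\|f\|_{m+1}+\|\tau\|_{m-1}+A_{m+2}(\|f\|+\|\tau\|).
\end{align*}
By interior elliptic estimates and (\ref{prod}), the $H^{m+1}$ norm of $\tau$ on $E\setminus\{y<s\}$ is at most $C_{m,s}R_m$.

The pair $\partial_x^mw$ solves (\ref{sysA}) with coefficients $a_1+mb_x$, $a_2$, $a_3+mk_x$, $a_4+mb_x$ and new right hand sides $F_m,G_m$. Apart from derivatives of $F,G$ and terms containing $\psi'$, these consist of the products
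\begin{align*}
\partial_x^ja_i\ \partial_x^{m-j}w\quad(j\ge1),\qquad \partial_x^j(b,k)\ \partial_x^{m+1-j}w\quad(j\ge2).
\end{align*}
By (\ref{prod}),
\[\|F_m\|+\|G_m\|+\|\partial_xG_m\|\le C_m(\|\partial_x^mw\|+R_m).\]
Also $\|\partial_x^{m+1}v(\cdot,0)\|\le C_m\|v(\cdot,0)\|\le C_mR_m$. Lemma \ref{energy} gives
\begin{align*}
\sup_y\|\partial_x^mw(\cdot,y)\|\le C_m(\|\partial_x^mw\|+R_m).
\end{align*}
On the other hand,
\begin{align*}
\|\partial_x^mw\|\le\sqrt s\,\sup_y\|\partial_x^mw(\cdot,y)\|+C_{m,s}R_m .
\end{align*}
Choosing $s=s(m)$ small, we find $\|\partial_x^mw\|\le C_mR_m$.

The system expresses $w_y$ through $w_x$ and terms of order zero. Induction on the number of $y$ derivatives therefore gives $\|\tau\|_m\le C_mR_m$. We absorb $\|\tau\|_{m-1}$ by interpolation and use Lemma \ref{basic} to obtain
\begin{align}\label{tameE}
\|\tau\|_m\le C_m\big(\|f\|_{m+1}+A_{m+2}\|f\|_1\big).
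\end{align}

\emph{Step 2: existence on $E$.} Let $k=0$ on $\partial E$, and replace $k$ by $k+\sigma\psi$ with $\sigma>0$ small. The new tensor is positive definite on $E$. Linear interpolation to $(g_0,h^*)$ gives a path of regular elliptic problems, so (\ref{bvp}) has index zero. It is injective by Lemma \ref{basic}, hence solvable. The estimate (\ref{tameE}) is uniform in $\sigma$. Letting $\sigma\to0$ we get a smooth solution on $E$, which is tame by Sobolev embedding.

\emph{Step 3: crossing $\partial E$.} Extend $(\tau,\zeta)$ to $E'$ by Seeley's operator \cite{Se}, which is bounded in every $C^m$. After subtracting this extension we may assume that $f=0$ on $E$. We look for a solution on $y\le0$ that vanishes to infinite order at $y=0$.

Put $t=-y$ and $p=-k$. Since $p$ is near $t/\epsilon$ and vanishes at $t=0$,
\begin{align*}
t/C\le p\le Ct,\qquad tp_t\le2p,\qquad |p_x|\le Ct .
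\end{align*}
First multiply $f$ by a cutoff function of $t$, with values in $[0,1]$, that vanishes near $t=0$. The strictly hyperbolic Cauchy problem then has a smooth solution vanishing near $t=0$. Put
\begin{align*}
e_m(t)^2=\sum_{j\le m}\int_{\mathbb S^1}\big(p(\partial_x^ju)^2+(\partial_x^jv)^2\big)dx,
\end{align*}
so that $\|(u,v)\|_{H^m(\mathbb S^1)}\le Ct^{-1/2}e_m$. From (\ref{sysA}),
\begin{align*}
(e_0^2)'=\int_{\mathbb S^1}\Big(&\big(p_t+(pb)_x\big)u^2+b_xv^2-2p_xuv\\
&-2pu(a_1u+a_2v+F)-2v(a_3u+a_4v+G)\Big)dx .
\end{align*}
Apply the same identity to the $x$ derivatives, and estimate the commutators by (\ref{prod}). This yields
\begin{align*}
e_m'\le\Big(\frac1t+\frac{C_m}{\sqrt t}\Big)e_m+C_m\Big(\|(F,G)\|_{H^m(\mathbb S^1)}+A_{m+1}\frac{e_0}{\sqrt t}\Big).
\end{align*}
Since $f=0$ at $t=0$, we have $\|(F,G)\|_{H^m(\mathbb S^1)}\le C_mt(|f|_{m+1}+A_m|f|_1)$, whatever the cutoff. Gronwall's inequality for $e_m/t$, used first with $m=0$, gives
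\begin{align*}
\|(u,v)(\cdot,t)\|_{H^m(\mathbb S^1)}\le C_mt^{3/2}\big(|f|_{m+1}+A_{m+1}|f|_1\big).
\end{align*}
We can thus remove the cutoff and pass to a limit with the same bounds. The system expresses $t$ derivatives through $x$ derivatives. Hence the limit is smooth and tame, and all its derivatives vanish at $t=0$ because those of $f$ do. This proves (1).

For (2), take any smooth form $\omega$ on $E'$, and solve as above with $f=-S_{g_0}\omega$. Then $\omega+\tau$ solves the homogeneous equation, and its trace lies in $\omega(\partial_y)|_{\partial E}+\mathcal W$. As $\omega$ is arbitrary and $\mathcal W$ has finite dimension, (2) follows.
\end{proof}

\section{A priori estimate in the hyperbolic region}

Near $\Omega$ choose smooth functions $\theta_1,\theta_2$, and put $Z_i^0=Z(\theta_i)$, so that:
\begin{enumerate}
\item[(i)] $\beta\le\theta_1<\alpha$, $\beta<\theta_2\le\alpha$, and $\theta_i$ has the sign of $r_i-r$;
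\item[(ii)] $\theta_2=\alpha$ for $r\le r''$, and $\theta_1=\beta$ for $r\ge r'$;
\item[(iii)] near $\Gamma_i$, the field $Z_i^0$ is a positive multiple of $\partial_\varphi-(r-r_i)^3\partial_r$.
\end{enumerate}
This is possible because $\beta<0<\alpha$. By (i), (ii) and (\ref{angles}) we have $0<\theta_2-\theta_1<\pi$. In this section $h_0$ is any indefinite tensor on $\Omega$ with null fields $Z_1^0,Z_2^0$. Both fields point into $\Omega$ along $\partial\Omega$.

Let $c_i^0,\mu_i^0$ be the coefficients of (\ref{sysB}) for $(g_0,h_0)$. As $Y_\pm$ are geodesic fields,
\begin{align}\label{triang}
c_2^0=\mu_2^0=0\ \text{ for }r\le r'',\qquad c_1^0=\mu_1^0=0\ \text{ for }r\ge r' .
\end{align}
On $\Gamma_i$ we have $Z_i^0=e_\varphi$ and $e_r=(Z_j^0-\cos\theta_j\,Z_i^0)/\sin\theta_j$. Since $\nabla_{e_\varphi}e_\varphi=-\kappa e_r$, it follows that
\begin{align}\label{damp}
c_1^0=-\kappa\cot\alpha>0\ \text{ on }\Gamma_1,\qquad c_2^0=-\kappa\cot\beta>0\ \text{ on }\Gamma_2 .
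\end{align}

\medskip

Fix $i$ and put $s=r-r_i$. A vector field $Z$ that is $C^6$ close to $Z_i^0$ is, near $\Gamma_i$, a positive multiple of $\partial_\varphi+\rho\,\partial_s$. Let $\Pi(s)=s+q(s)$ be its return map to $\{\varphi=0\}$. For $Z_i^0$ we have $\Pi(s)=s(1+4\pi s^2)^{-1/2}$, so $q'''(0)=-12\pi$. Thus for nearby $Z$ we have $q'''\le-1$ on a fixed interval about $0$, and $q''$ has a unique zero $s_0$ there. Define
\begin{align*}
\G(Z)=\big(q(s_0),q'(s_0)\big)\in\R^2 .
\end{align*}
The map $(s,Z)\mapsto\Pi(s)$ is of class $C^6$ for $Z$ in the Banach space $C^6$, so $\G$ is of class $C^4$. If $\G(Z)=0$, then on that interval
\begin{align}\label{cubic}
|q'(s)|\le C(s-s_0)^2,\qquad (s-s_0)\,q(s)\le-(s-s_0)^4/C .
\end{align}

At $Z_i^0$ we have $\rho=-s^3$. The variational equation shows that a variation $\dot\rho$ produces $\dot q(s)=\int_0^{2\pi}\dot\rho(\varphi,s)d\varphi+O(s^2)$. Since $q'(0)=q''(0)=0$, the motion of $s_0$ does not contribute, and
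\begin{align}\label{dG}
\dot\G=\Big(\int_{\Gamma_i}\dot\rho\,d\varphi,\ \int_{\Gamma_i}\partial_s\dot\rho\,d\varphi\Big).
\end{align}
For $h$ near $h_0$, with null fields $Z_1,Z_2$, we put $\G(h)=(\G(Z_1),\G(Z_2))\in\R^4$. This does not depend on the lengths of the $Z_i$.

Let $C_0^\infty(\Omega)$ denote the smooth functions or tensors that vanish near $\partial\Omega$.

\begin{lemm}\label{transport}
Let $c^0$ be a smooth function on $\Omega$ whose integral over $\Gamma_i$, with respect to arc length, is positive. Let $(Z,c)$ be near $(Z_i^0,c^0)$, with $\G(Z)=0$. Then for each $F\in C_0^\infty(\Omega)$ there is a unique $w\in C_0^\infty(\Omega)$ with $Zw+cw=F$, and
\begin{align*}
|w|_m\le C_m\big(|F|_m+(1+|Z|_{m+1}+|c|_{m+1})|F|_0\big)\qquad\text{for all }m\ge0 .
\end{align*}
Moreover, $w$ vanishes at every point along whose backward orbit $F$ vanishes.
\end{lemm}

\begin{proof}
In this proof $A_m=1+|Z|_m+|c|_m$. Let $\Theta_t$ be the flow of $-Z$. Put
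\begin{align*}
P_tF=\exp\Big(-\int_0^tc\circ\Theta_{t'}\,dt'\Big)\,F\circ\Theta_t
\end{align*}
at points whose orbit stays in $\Omega$ up to time $t$, and $P_tF=0$ elsewhere. This is a semigroup on $C_0^\infty(\Omega)$.

Fix a thin annulus about $\Gamma_i$ in which (\ref{cubic}) applies, and in which each full turn of an orbit adds at least a fixed positive amount to $\int c\,dt$. For $Z$ near $Z_i^0$, a backward orbit that is outside this annulus never enters it, and leaves $\Omega$ in bounded time. So the exponential factor is at most $Ce^{-\gamma t}$, with $\gamma>0$ fixed.

We claim that for every $\sigma>0$
\begin{align}\label{subexp}
|d\Theta_t|\le C_\sigma e^{\sigma t},
\end{align}
uniformly in $Z$. It suffices to consider orbits in the thin annulus. By (\ref{cubic}), the iterates of $\Pi^{-1}$ move away from $s_0$, and for any $\sigma'>0$ at most $C_{\sigma'}$ of them satisfy $|s-s_0|\ge\sigma'$. Hence $(\Pi^{-n})'\le C_{\sigma'}(1+C\sigma'^2)^n$. Write $d\Theta_t(\partial_s)=\xi(t)\partial_s+\xi_*(t)Z$. We have just shown that $\xi$ grows more slowly than any exponential. The flow preserves $Z$, so the variational equation gives $|\xi_*'|\le C|\xi|$. This proves (\ref{subexp}).

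Fix $m\ge1$. For $t\le T$, Gronwall's inequality bounds the derivatives of order $j$ of $\Theta_t$ and of the exponential factor by $C_{j,T}A_j$. In a derivative of order $m$ of $P_tF$, the terms with $m$ derivatives on $F$ are at most $C_me^{-\gamma t}|d\Theta_t|^m|F|_m$. The other terms are at most
\begin{align*}
C_{m,T}\sum_{j<m}A_{m+1-j}|F|_j\le C_{m,T}\big(|F|_{m-1}+A_{m+1}|F|_0\big).
\end{align*}
Take $\sigma=\gamma/(2m)$ in (\ref{subexp}), then take $T=T(m)$ large, and finally interpolate $|F|_{m-1}$. We obtain
\begin{align*}
|P_TF|_m\le\tfrac12|F|_m+C_mA_{m+1}|F|_0 .
\end{align*}
The same bound holds for $P_t$, $t\le T$, with $C_m$ in place of $\frac12$. Iterating, and using $|P_tF|_0\le Ce^{-\gamma t}|F|_0$, we get
\begin{align*}
\int_0^\infty|P_tF|_m\,dt\le C_m\big(|F|_m+A_{m+1}|F|_0\big).
\end{align*}
Therefore $w=\int_0^\infty P_tF\,dt$ has all the stated properties. A solution of the homogeneous equation satisfies $w=P_tw$ for all $t$, so it vanishes.
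\end{proof}

\begin{prop}\label{prop-hyp}
If $(g,h)$ is near $(g_0,h_0)$ on $\Omega$ and $\G(h)=0$, then for each $f\in C_0^\infty(\Omega)$ equation (\ref{lin}) has a tame solution in $C_0^\infty(\Omega)$. For $(g,h)=(g_0,h_0)$, this solution vanishes on $\{r\ge r_2\}$ if $f$ does, and on $\{r\le r_1\}$ if $f$ does.
\end{prop}

\begin{proof}
By (\ref{damp}) and Lemma \ref{transport}, $Z_i+c_i$ has an inverse $T_i$ on $C_0^\infty(\Omega)$. With $K=T_1\mu_1T_2\mu_2$, the system (\ref{sysB}) becomes
\begin{align*}
w_1=Kw_1+T_1(\mu_1T_2F_2+F_1),\qquad w_2=T_2(\mu_2w_1+F_2).
\end{align*}

We first show that $|Kw|_0\le\frac12|w|_0$. Let $\vartheta(r)$ be a cutoff function equal to $0$ for $r\le r'$ and to $1$ for $r\ge r''$. By (\ref{triang}), the function $(1-\vartheta)\mu_2$ is as small as we wish. Since $Z_2r>0$ for $r\le r'$, the function $T_2(\vartheta\mu_2w)$ is supported in $\{r\ge r'\}$, and there $\mu_1$ is as small as we wish. The $T_i$ are uniformly bounded in $C^0$, so the claim follows.

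Next we show that $K$ gains a derivative. Let $w_2=T_2H$ and $w_1=T_1(\mu_1w_2)$, with $H\in C_0^\infty(\Omega)$. Write $[Z_1,Z_2]=\xi_1Z_1+\xi_2Z_2$. The function $w'=Z_2w_1$ satisfies
\begin{align}\label{comm}
Z_1w'+(c_1-\xi_2)w'=\mu_1Z_2w_2+(Z_2\mu_1+\xi_1\mu_1)w_2-(Z_2c_1+\xi_1c_1)w_1 .
\end{align}
For $(g_0,h_0)$ we have $\exp(-\int_{\Gamma_1}\xi_2)=\Pi'(0)=1$. So $c_1-\xi_2$ has positive integral over $\Gamma_1$, and Lemma \ref{transport} applies to (\ref{comm}). Now $Z_2w_2=H-c_2w_2$ and $Z_1w_1=\mu_1w_2-c_1w_1$. Hence both $Z_1w_1$ and $Z_2w_1$ are bounded in $C^m$ by $C_m(|H|_m+A_{m+2}|H|_0)$. Taking $H=\mu_2w$ we find
\begin{align*}
|Kw|_{m+1}\le C_m\big(|w|_m+A_{m+2}|w|_0\big).
\end{align*}
By induction on $m$,
\[\sum_{n\ge0}|K^nw|_m\le C_m(|w|_m+A_{m+2}|w|_0).\]
The Neumann series therefore gives a tame solution. Its terms all vanish on a fixed neighborhood of $\partial\Omega$.

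For the last assertion, note that the backward orbits of both $Z_1^0$ and $Z_2^0$ that start in $\{r>r_2\}$ stay there until they leave $\Omega$. The same holds for $\{r<r_1\}$.
\end{proof}

The next lemma will provide infinitesimal bendings whose normal components on $\Gamma_i$ are independent.

\begin{lemm}\label{finite}
There is an integer $n_0$, depending only on $g_0,\theta_1,\theta_2$, with the following property. Let $\{i,j\}=\{1,2\}$, and consider the smooth solutions of $S_{g_0}\tau+\zeta h_0=0$ on $\Omega$ with $\zeta=0$ on $\Gamma_i$. Their traces $w_j|_{\Gamma_i}$ form a space of dimension at most $n_0$.
\end{lemm}

\begin{proof}
By symmetry let $i=1$. Near $\Gamma_1$ we have $Z_2w_2=0$ by (\ref{triang}). On $\Gamma_1$, the equation for $w_1$ in (\ref{sysB}) and equation (\ref{comm}) are periodic ordinary differential equations whose coefficients have positive mean. Hence
\[\max_{\Gamma_1}(|w_1|+|Z_2w_1|)\le C\max_{\Gamma_1}|w_2|.\]
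Since $\zeta=0$ on $\Gamma_1$, we also have there
\begin{align*}
0=2S_{g_0}\tau(Z_1,Z_2)=Z_1w_2+Z_2w_1-\tau(\nabla_{Z_1}Z_2+\nabla_{Z_2}Z_1).
\end{align*}
So $\max_{\Gamma_1}|Z_1w_2|\le C\max_{\Gamma_1}|w_2|$. If $n_0$ is large, a function on $\Gamma_1$ that satisfies this inequality and vanishes at $n_0$ equally spaced points is zero.
\end{proof}

\begin{rema}
The construction needs an ambient metric of nonconstant curvature. Let $Z=Z_i$, let $e$ be a unit tangent field orthogonal to $Z$, and put $\phi=h(Z,e)$. A direct computation gives
\begin{align*}
(\nabla_Zh)(e,Z)-(\nabla_eh)(Z,Z)=\phi\,\big(2c_i+2\operatorname{div}Z+Z\log|\phi|\big).
\end{align*}
In a space form the left hand side vanishes by the Codazzi equation. Then $\int c_i=-\log\Pi'$ along a closed asymptotic curve, so $\Pi'=1$ leaves no damping.
\end{rema}

\section{Stable isometric embedding}

We first join the pieces constructed above.

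\begin{prop}\label{prop-global}
There is a smooth nowhere vanishing symmetric tensor $h_0$ on $\Sigma$, with null fields $Z_1^0,Z_2^0$ on $\Omega$, such that:
\begin{enumerate}
\item If $(g,h)$ is near $(g_0,h_0)$ and $\G(h)=0$, then (\ref{lin}) has a smooth tame solution on $\Sigma$ for every smooth $f$.
\item There are smooth solutions $(\tau_j,\zeta_j)$, $1\le j\le4$, of $S_{g_0}\tau+\zeta h_0=0$ on $\Sigma$ as follows. The functions $\zeta_1,\zeta_2$ are linearly independent on $\Gamma_1$ and vanish to infinite order on $\Gamma_2$. The functions $\zeta_3,\zeta_4$ are linearly independent on $\Gamma_2$ and vanish to infinite order on $\Gamma_1$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: definition of $h_0$.} We extend $\theta_1,\theta_2$ to $r_-<r\le r_0$. By Proposition \ref{prop-ell}(2), there are $n_0+2$ solutions $\tau$ of the homogeneous equation for $(g_0,h^\epsilon)$ on $E_-\cup\{-y_0\le y\le0\}$ whose components $\tau(Y_-)$ are linearly independent on $\{y=0\}$. For $y<0$ the null directions of $h^\epsilon$ are $Y_-\pm\sqrt{|y|/\epsilon}\,\partial_x$. Choose $\eta<y_0/2$ so small that the $\tau(Y_-)$ are still independent on $\{y=-\eta\}$, and that for $-2\eta\le y<0$ the angles of these directions satisfy
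\begin{align*}
0<\tilde\theta_1<\alpha<\tilde\theta_2<\pi .
\end{align*}

Extend $\theta_1$ with values in $(0,\alpha)$, so that $\theta_1=\tilde\theta_1$ for $-2\eta\le y<0$. Let $0<\eta'<\eta$. Put $\theta_2=\tilde\theta_2$ for $-\eta\le y<0$, and $\theta_2=\alpha$ between $\{y=-\eta-\eta'\}$ and $\Omega$. In the remaining layer, interpolate between $\tilde\theta_2$ and $\alpha$ by a cutoff function of $y$ with gradient $O(1/\eta')$.

Both fields $Z(\theta_i)$ increase $r$ on $r_-<r<r_1$. So our solutions, restricted to $y\ge-\eta$, continue to solutions $\hat\tau$ on $\{r<r_1\}$ of the homogeneous system with these null fields. In the layer, $\hat\tau-\tau$ solves (\ref{sysB}) with zero Cauchy data, bounded $F_i$, and coefficients of size $O(1/\eta')$. The two fields are transverse to each other and to the circles $y=\text{const}$, uniformly in $\eta'$. Gronwall's inequality along characteristics gives $|\hat\tau-\tau|\le C\eta'$ in the layer. Fix $\eta'$ so small that the $\hat\tau(Y_-)$ are independent on $\{y=-\eta-\eta'\}$.

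On $r_3\le r<r_+$ we proceed in the same way, with $Y_+$ in place of $Y_-$ and the indices exchanged. There $-\pi<\theta_1\le\beta<\theta_2<0$.

Let $\omega_i$ be a smooth nonvanishing $1$-form on $r_-<r<r_+$ that annihilates $Z(\theta_i)$. Where $-\eta\le y<0$, one of the tensors $\pm h^\epsilon$ is a positive multiple of the symmetric product $\omega_1\omega_2$. A partition of unity now gives a tensor $h_0$ that equals $h^\epsilon$ or $-h^\epsilon$ on each of the sets $E_\pm\cup\{-\eta\le y\le0\}$, and is a positive multiple of $\omega_1\omega_2$ on $r_-<r<r_+$.

\emph{Step 2: proof of (1).} Near $\partial E_\pm$ the set $\{\det h=0\}$ is a graph $y=\gamma(x)$, with $\gamma$ near $0$ and $|\gamma|_m\le C_mA_m$. Pull back $(g,h,f)$ by the diffeomorphism
\[(x,y)\mapsto(x,y+\vartheta(y)\gamma(x)),\]
where $\vartheta$ is a fixed cutoff function in the collar, equal to $1$ near $0$. This preserves equation (\ref{lin}), nearness to $(g_0,h_0)$, tame estimates and $\G(h)$. So we may assume that $k=0$ on $\partial E_\pm$.

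Solve (\ref{lin}) near $E_\pm$ by Proposition \ref{prop-ell}, cut off the solutions, and subtract. The new $f$ vanishes on a fixed neighborhood of $E_-\cup E_+$. Next solve the strictly hyperbolic Cauchy problems with zero data, from this neighborhood to slightly inside $\Omega$ on each side. Cut off inside $\Omega$ and subtract again. The remaining $f$ belongs to $C_0^\infty(\Omega)$, and Proposition \ref{prop-hyp} applies. Each of these steps is tame.

\emph{Step 3: proof of (2).} Multiply each solution $\hat\tau$ of Step 1, together with its $\zeta$, by a cutoff function that equals $1$ near $\{r\le r_0\}$ and is supported in $\{r<r_1\}$. Correct the error by Proposition \ref{prop-hyp}. We obtain $n_0+2$ solutions of the homogeneous equation on $\Sigma$. They agree with the $\hat\tau$ for $r\le r_0$ and vanish outside $\{r<r_2\}$.

Between $\{y=-\eta-\eta'\}$ and $\Gamma_1$ the null field $Z_2^0=Y_-$ is geodesic, so $w_2$ is constant along it. Hence the traces $w_2|_{\Gamma_1}$ are linearly independent. By Lemma \ref{finite}, the traces $\zeta|_{\Gamma_1}$ span a space of dimension at least two. This gives the solutions with $j=1,2$. Starting from $E_+$ gives those with $j=3,4$.
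\end{proof}

We can now prove Theorem \ref{thm-stable}.

\begin{proof}
\emph{Step 1: the ambient metric.} Let $\bar g_0$ be a metric on $\Sigma\times\R$ which near $z=0$ has the form
\begin{align*}
\bar g_0=dz^2+g_0+2zh_0+Lz^2Q .
\end{align*}
The number $L$ and the symmetric tensor $Q$ on $\Sigma$ are chosen below. For any choice, $\Sigma\times\{0\}$ has fundamental forms $g_0$ and $h_0$.

For a small section $W=(W^T,W^\perp)$ of $T\Sigma\oplus\R$, consider the embedding $X_W=(\exp^{g_0}W^T,W^\perp)$. Given $\bar g$ near $\bar g_0$, let $\Phi(W)=X_W^*\bar g$, and write $\G(W)$ for the value of $\G$ at the second fundamental form of $X_W$. By the usual differentiability of composition, $(W,\bar g)\mapsto\G(W)$ is of class $C^3$ near $(0,\bar g_0)$ in $C^{10}\times C^{10}$.

Put $B_j=(\tau_j^\sharp,\zeta_j)$, with $(\tau_j,\zeta_j)$ from Proposition \ref{prop-global}. For $\bar g=\bar g_0$ we have $\Phi'(0)B_j=0$. We choose $Q$ and $L$ so that
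\begin{align}\label{matrix}
\text{the $4\times4$ matrix with columns $\G'(0)B_j$ is invertible.}
\end{align}

Along $X_{tB_j}$ the term $Lz^2Q$ changes $\partial_z\bar g_0$ by $2Lt\zeta_jQ$. It changes $\bar g_0$ and its other first derivatives by $O(t^2)$. Hence it adds exactly $L\zeta_jQ$ to the first variation of $h$. The matrix in (\ref{matrix}) is thus $M_0+LM_1$, where $M_0$ does not depend on $L$, and the columns of $M_1$ are the variations of $\G(h)$ in the directions $\dot h=\zeta_jQ$.

Near $\Gamma_1$ we have $h_0(\partial_\varphi,\partial_s)\ne0$, and we take
\begin{align*}
Q=-2h_0(\partial_\varphi,\partial_s)\big(p_0(\varphi)+s\,p_1(\varphi)\big)\,d\varphi^2 .
\end{align*}
Differentiating $h(\partial_\varphi+\rho\partial_s,\partial_\varphi+\rho\partial_s)=0$ in the direction $\zeta_jQ$ gives $\dot\rho=\zeta_j(p_0+sp_1)+O(s^3)$. By (\ref{dG}), the first two entries of the $j$-th column of $M_1$ are
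\begin{align*}
\int_{\Gamma_1}\zeta_jp_0\,d\varphi,\qquad \int_{\Gamma_1}\big(\partial_s\zeta_j\,p_0+\zeta_jp_1\big)d\varphi .
\end{align*}
They vanish for $j=3,4$. Since $\zeta_1,\zeta_2$ are independent on $\Gamma_1$, we can choose first $p_0$ and then $p_1$ so that for $j=1,2$ they form the identity matrix. Define $Q$ near $\Gamma_2$ in the same way, and extend it to $\Sigma$. Then $M_1=I$, and (\ref{matrix}) holds for large $L$. This fixes $\bar g_0$.

\emph{Step 2: the constrained equation.} Fix $a>0$. By (\ref{matrix}) and the implicit function theorem, there is a $C^3$ map $\sigma=\sigma(W,\bar g)\in\R^4$, defined near $(0,\bar g_0)$ in $C^{10}\times C^{10}$ and vanishing at that point, such that
\begin{align*}
\G(\hat W)=0,\qquad \hat W=W+\sum_j\sigma_jB_j .
\end{align*}
Put $\Psi(W)=\Phi(\hat W)-g$. We verify the hypotheses of Lemma \ref{NM} for a large absolute integer $d$, when $|W|_{2d}$ and $|\bar g-\bar g_0|_{2d}$ are small. The constants $C_m$ will depend on $(g,\bar g)$ only through a bound for $|g|_{m+2d}+|\bar g|_{m+2d}$.

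The map $\Phi$ is a first order differential operator, the $B_j$ are smooth, and $\sigma$ has bounded derivatives up to order two. This gives (1) and (2).

For (3), note that the fundamental forms of $X_{\hat W}$ are near $(g_0,h_0)$, have $C^m$ norms at most $C_m(1+|W|_{m+2})$, and satisfy $\G=0$. Variations $V$ of $\hat W$ correspond to pairs $(\tau,\zeta)$ by a pointwise linear isomorphism which depends on the $1$-jet of $\hat W$. So Proposition \ref{prop-global} gives a solution $V^0$ of $\Phi'(\hat W)V^0=f$ with the bounds in (3).

Apply this to the right hand side $-\Phi'(\hat W)B_j$, which tends to zero as $(W,\bar g)\to(0,\bar g_0)$, and add $B_j$. We obtain sections $\tilde B_j$ with
\begin{align*}
\Phi'(\hat W)\tilde B_j=0,\qquad |\tilde B_j|_m\le C_m(1+|W|_{m+d}),
\end{align*}
and with $|\tilde B_j-B_j|_{10}$ as small as we wish. By (\ref{matrix}) there are numbers $t_j$, with $|t_j|\le C|V^0|_{10}\le C|f|_d$, such that $V=V^0+\sum t_j\tilde B_j$ satisfies $\G'(\hat W)V=0$. Differentiating the identity $\G(\hat W)=0$ shows that the derivative of $\sigma$ in the direction $V$ vanishes. Hence $\Psi'(W)V=\Phi'(\hat W)V=f$, and (3) holds.

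Take $l=25d$. The number $\delta_1$ of Lemma \ref{NM} is then uniform for $(g,\bar g)$ in a $C^l$ neighborhood of $(g_0,\bar g_0)$, while $|\Psi(0)|_d\to0$ as $(g,\bar g)\to(g_0,\bar g_0)$ in $C^l$. So for small $\delta$ there is a smooth $W$ with $\Psi(W)=0$. If $\delta_0$ and $\delta$ are small, $X_{\hat W}$ is $C^1$ close to the inclusion of $\Sigma\times\{0\}$. It is the required isometric embedding into $\Sigma\times(-a,a)$.
\end{proof}

\section{Isometric embedding into a fixed manifold}

\begin{proof}[Proof of Theorem \ref{thm-universal}]
Let $(\Sigma,g_0)$ be closed and orientable, and let $\bar g_0$ be given by Theorem \ref{thm-stable}. By the Nash--Kuiper theorem \cite{Na,K}, $(\Sigma,g_0)$ has a $C^1$ isometric embedding into Euclidean $\R^3$. Approximate it in $C^1$ by a smooth embedding, and take a thin tubular neighborhood. As $\bar g_0=g_0+dz^2$ along $z=0$, we obtain $a>0$ and an embedding $\iota:\Sigma\times[-2a,2a]\to\R^3$ with
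\begin{align*}
\lambda^{-1/2}\iota^*g_E\le\bar g_0\le\lambda^{1/2}\iota^*g_E .
\end{align*}
Let $\delta$ correspond to $a$ in Theorem \ref{thm-stable}, and put $\mathcal U(g_0)=\{g:|g-g_0|_l<\delta/2\}$.

The space of smooth metrics on $\Sigma$ is second countable, and there are countably many diffeomorphism types of $\Sigma$. So countably many sets $\mathcal U(g_j)$, with data $\Sigma_j,\bar g_j,a_j,\delta_j,\iota_j$, contain all closed orientable Riemannian surfaces up to isometry.

After translations, the images of the $\iota_j$ are disjoint and form a locally finite family. A partition of unity gives a smooth metric between $\lambda^{-1/2}g_E$ and $\lambda^{1/2}g_E$ whose pullback by $\iota_j$ is $\bar g_j$ on $\Sigma_j\times[-a_j,a_j]$. By Whitney's theorem \cite{Wh}, real analytic functions on $\R^3$ are dense in the fine $C^l$ topology. Hence there is a real analytic metric $\bar g$ between $\lambda^{-1}g_E$ and $\lambda g_E$ such that
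\begin{align}\label{plant}
|\iota_j^*\bar g-\bar g_j|_l<\delta_j/2\qquad\text{on }\Sigma_j\times[-a_j,a_j]
\end{align}
for all $j$. By Theorem \ref{thm-stable}, every metric in every $\mathcal U(g_j)$ is induced by a smooth embedding into $(\R^3,\bar g)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-generic}]
Keep the data of the previous proof. Let $\mathcal O_j$ be the set of metrics $\bar g$ on $N$ that satisfy (\ref{plant}) for some embedding $\iota_j$ of $\Sigma_j\times[-a_j,a_j]$ into $N$. This set is open. It is dense, because $\Sigma_j\times[-2a_j,2a_j]$ embeds in a ball, and this ball can be chosen outside any given compact set.

Fix $o\in N$. Let $\mathcal O_j'$ be the set of metrics for which $\operatorname{dist}(o,N\setminus K)>j$ for some compact $K$. It is open, and it is dense since we may enlarge the metric on a distant shell. Every metric in $\bigcap_j(\mathcal O_j\cap\mathcal O_j')$ is complete and has the required property.

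For the last assertion, choose the countable family so that it covers the nonorientable surfaces too, with $a_j=1$. Regard $\Sigma_j\times[-1,1]$ as part of $\Sigma_j\times\mathbb S^1$, and extend $\bar g_j$ to this closed manifold. Join these manifolds in a chain by connected sums, away from the sets $\Sigma_j\times[-1,1]$, using necks of length at least one. The result is complete and connected, and Theorem \ref{thm-stable} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-convex}]
Let $X$ be a smooth immersion satisfying (\ref{ellip}), with fundamental forms $g_0,h$. Write nearby immersions as $X_W=\exp_XW$, and let $\Phi(W)=X_W^*\bar g$. The operator $P\tau=S_{g_0}\tau$ modulo $h$ is elliptic. Deforming $\pm h$ to $g_0$ turns it into the conformal Killing operator, so its index is $3\chi(\Sigma)$ by the Riemann--Roch theorem.

Let $f_1,\dots,f_n$ be smooth tensors that give a basis of its cokernel. Then $\dim\ker P=n+3\chi(\Sigma)<n$. For a field $V$ along $X$, let $\pi V$ be the $L^2$ projection of its tangential part onto $\ker P$. For $t\in\R^n$ we have
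\begin{align}\label{fred}
\|V\|_2+|t|\le C\Big(\big\|\Phi'(W)V-\sum t_jf_j\big\|_2+|\pi V|\Big).
\end{align}
For $W=0$ this follows from the elliptic estimate for $(\tau,\zeta)\in H^3\times H^2$. It persists when $|W|_6$ is small. Indeed, if $V$ is decomposed along $X_W$, the operator in (\ref{lin}) from $H^3\times H^2$ to $H^2$ depends continuously on $W$.

Let $\mathcal B$ be the set of smooth $W$ with $|W|_7<\delta$. Its closure $\bar{\mathcal B}$ in $C^6$ is compact, so the $C^\infty$ closure of $\Phi(\mathcal B)$ lies in $\Phi(\bar{\mathcal B})$. Let $g$ be any metric, and suppose that
\[\Phi(W)=g+\sum t_jf_j,\qquad \Phi(W')=g+\sum t_j'f_j,\qquad W,W'\in\bar{\mathcal B}.\]
For $V=W'-W$, Taylor's formula and interpolation give
\begin{align*}
\big\|\Phi'(W)V-\sum(t_j'-t_j)f_j\big\|_2\le C|V|_3^2\le C|V|_0|V|_6\le C\delta\|V\|_2 .
\end{align*}
For small $\delta$, (\ref{fred}) yields $|t'-t|\le C|\pi W'-\pi W|$. So the set of $t$ with $g+\sum t_jf_j\in\Phi(\bar{\mathcal B})$ is a Lipschitz image of a subset of $\ker P$, and has measure zero in $\R^n$. Hence $\Phi(\mathcal B)$ is nowhere dense. Countably many neighborhoods of this kind cover the space of smooth immersions satisfying (\ref{ellip}), and the theorem follows.
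\end{proof}

\section{Appendix}

We prove Lemma \ref{NM} by Moser's scheme \cite{M}. Let $J_\Lambda$, $\Lambda\ge1$, be the usual smoothing operators, so that for $m\le m'$
\begin{align*}
|J_\Lambda V|_{m'}\le C\Lambda^{m'-m}|V|_m,\qquad |V-J_\Lambda V|_m\le C\Lambda^{m-m'}|V|_{m'} .
\end{align*}
Let $\Lambda_0$ be large, and put $\Lambda_{n+1}=\Lambda_n^{3/2}$, $J_n=J_{\Lambda_n}$ and $\delta_1=\Lambda_0^{-10d}$. Starting from $W_0=0$, solve $\Psi'(W_n)V_n=-\Psi(W_n)$ as in (3), and set $W_{n+1}=W_n+J_nV_n$. We show by induction that
\begin{align}\label{ind}
|W_n|_{2d}\le\delta_0,\qquad |\Psi(W_n)|_d\le\Lambda_n^{-10d}.
\end{align}

Assume this up to step $n$. By (3), $|V_n|_0\le C\Lambda_n^{-10d}$, so $|J_nV_n|_{2d}\le C\Lambda_n^{-8d}$. Summing over the steps gives the first inequality for $n+1$ when $\Lambda_0$ is large.

By (1) and (3), $|V_n|_m\le C_m(1+|W_n|_{m+2d})$. Thus for $m\ge2d$,
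\begin{align*}
1+|W_{n+1}|_m\le C_m\Lambda_n^{2d}(1+|W_n|_m).
\end{align*}
Since $\prod_{j<n}\Lambda_j\le\Lambda_n^2$, it follows, with new constants, that
\begin{align}\label{high}
|V_n|_m\le C_m^{\,n+1}\Lambda_n^{4d}\qquad\text{for all }m .
\end{align}
By (2), and by (\ref{high}) with $m=22d$,
\begin{align*}
|\Psi(W_{n+1})|_d\le C|V_n-J_nV_n|_{2d}+C|J_nV_n|_{2d}^2\le C^{\,n+1}\Lambda_n^{-16d}.
\end{align*}
This is at most $\Lambda_n^{-15d}=\Lambda_{n+1}^{-10d}$ for every $n$, if $\Lambda_0$ is large. The choice of $\Lambda_0$ involves only the constants of the lemma with index at most $23d$. This proves (\ref{ind}).

Finally, for each $m$, interpolation and (\ref{high}) give
\begin{align*}
|J_nV_n|_m\le C_m|V_n|_0^{1/2}|V_n|_{2m}^{1/2}\le C_m^{\,n+1}\Lambda_n^{-3d},
\end{align*}
which is summable in $n$. So $W_n$ converges in $C^\infty$, and by (2) and (\ref{ind}) its limit is a zero of $\Psi$. \qed

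\begin{thebibliography}{99}

\bibitem{G} M. Gromov, \emph{Partial differential relations}, Springer, 1986.

\bibitem{GL} P. Guan and S. Lu, \emph{Curvature estimates for immersed hypersurfaces in Riemannian manifolds}, Invent. Math. 208 (2017), 191--215.

\bibitem{H} R. S. Hamilton, \emph{The inverse function theorem of Nash and Moser}, Bull. Amer. Math. Soc. 7 (1982), 65--222.

\bibitem{HK} Q. Han and M. Khuri, \emph{Rigidity in the class of orientable compact surfaces of minimal total absolute curvature}, Differential Geom. Appl. 29 (2011), 463--472.

\bibitem{HL} Q. Han and F.-H. Lin, \emph{On the isometric embedding of torus in $\R^3$}, Methods Appl. Anal. 15 (2008), 197--204.

\bibitem{K} N. H. Kuiper, \emph{On $C^1$-isometric imbeddings I, II}, Indag. Math. 17 (1955), 545--556, 683--689.

\bibitem{La1} F. Labourie, \emph{Immersions isom\'etriques elliptiques et courbes pseudo-holomorphes}, J. Differential Geom. 30 (1989), 395--424.

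\bibitem{La2} F. Labourie, \emph{M\'etriques prescrites sur le bord des vari\'et\'es hyperboliques de dimension 3}, J. Differential Geom. 35 (1992), 609--626.

\bibitem{LY} A. Lasota and J. A. Yorke, \emph{On the existence of invariant measures for piecewise monotonic transformations}, Trans. Amer. Math. Soc. 186 (1973), 481--488.

\bibitem{LW} C. Li and Z. Wang, \emph{The Weyl problem in warped product spaces}, J. Differential Geom. 114 (2020), 243--304.

\bibitem{LS} S. Li and X. Su, \emph{On the degenerate Weyl problem on isometric immersions}, arXiv:2609.28905.

\bibitem{Lin} C.-S. Lin, \emph{The local isometric embedding in $\R^3$ of two-dimensional Riemannian manifolds with Gaussian curvature changing sign cleanly}, Comm. Pure Appl. Math. 39 (1986), 867--887.

\bibitem{Lu} S. Lu, \emph{On Weyl's embedding problem in Riemannian manifolds}, Int. Math. Res. Not. 2020, 3229--3259.

\bibitem{LuW} Y. Luo and Q. Wang, \emph{A smooth metric without local $C^2$ isometric immersions in $\R^3$}, arXiv:2612.41924.

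\bibitem{M} J. Moser, \emph{A rapidly convergent iteration method and non-linear partial differential equations I}, Ann. Scuola Norm. Sup. Pisa 20 (1966), 265--315.

\bibitem{Na} J. Nash, \emph{$C^1$ isometric imbeddings}, Ann. of Math. 60 (1954), 383--396.

\bibitem{N} L. Nirenberg, \emph{The Weyl and Minkowski problems in differential geometry in the large}, Comm. Pure Appl. Math. 6 (1953), 337--394.

\bibitem{Ol} O. A. Oleinik, \emph{On the Cauchy problem for weakly hyperbolic equations}, Comm. Pure Appl. Math. 23 (1970), 569--586.

\bibitem{O1} OpenAI, \emph{A smooth metric with no local isometric immersion into three-space}, preprint, 2026, github.com/openai/math.

\bibitem{O2} OpenAI, \emph{Smooth isometric immersions of closed surfaces into Euclidean four-space}, preprint, 2026, github.com/openai/math.

\bibitem{P} A. V. Pogorelov, \emph{Extrinsic geometry of convex surfaces}, Amer. Math. Soc., 1973.

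\bibitem{Se} R. T. Seeley, \emph{Extension of $C^\infty$ functions defined in a half space}, Proc. Amer. Math. Soc. 15 (1964), 625--626.

\bibitem{V} I. N. Vekua, \emph{Generalized analytic functions}, Pergamon Press, 1962.

\bibitem{W} H. Weyl, \emph{\"Uber die Bestimmung einer geschlossenen konvexen Fl\"ache durch ihr Linienelement}, Vierteljahrsschr. Naturforsch. Ges. Z\"urich 61 (1916), 40--72.

\bibitem{Wh} H. Whitney, \emph{Analytic extensions of differentiable functions defined in closed sets}, Trans. Amer. Math. Soc. 36 (1934), 63--89.

\end{thebibliography}

\end{document}
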